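\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\title{Spectral averaging over diagonal phases\\ and Wigner-Dyson statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Tr}{\mbox{\rm Tr}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\Dd}{{\cal D}}
\newcommand{\Ff}{{\cal F}}
\newcommand{\Gg}{{\cal G}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Rr}{{\cal R}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Vv}{{\cal V}}
\newcommand{\Zz}{{\cal Z}}
\newcommand{\one}{{\bf 1}}

\begin{document}

\maketitle

\begin{abstract}
A deterministic symmetric unitary $N\times N$ matrix $S$ is multiplied by $N$ independent uniform phases. Suppose that the entries of the Markov matrix $|S_{ab}|^2$ and of its Green function are below a negative power of $\log N$. Then the eigenphases converge locally to the GOE sine process and the eigenvectors obey the Porter-Thomas law. This proves a quantitative form of Tanner's conjecture in the symmetric case. It also yields Wigner-Dyson statistics for the kicked rotor with random phases, in dimension one up to the predicted localization length divided by a power of its logarithm, and in higher dimensions up to stretched exponential sizes.
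\end{abstract}

\section{Introduction}

Spectral averaging is most explicit when one averages over all boundary conditions. For Jacobi matrices with matrix entries this was done by Carmona and Lacroix \cite{CL} over the symmetric unitaries, and by Sadel and Schulz-Baldes \cite{SSB} over the unitary group. The latter work also shows that certain averages over fewer parameters still give measures equivalent to the Lebesgue measure. The disorder in a wire or a solid is an average of this second kind, with one random variable per site. According to the picture going back to Thouless \cite{Tho}, this small average should act like the Haar average down to the scale of the level spacing, as long as the conductance is large. The eigenvalues should then follow Wigner-Dyson statistics.

\vspace{.2cm}

Such statements are now theorems for random band matrices \cite{YY,ER,DYYY}; see also \cite{LY} for exponential lower bounds on their localization length in dimension two. These models have many random entries in each row, which gives access to Dyson's Brownian motion. For diagonal disorder, GOE statistics was obtained by Valk\'o and Vir\'ag \cite{VV} and by Sadel and Vir\'ag \cite{SV} along special sequences of long boxes with vanishing disorder. The recent proof of absolutely continuous spectrum for the Anderson model \cite{O1} concerns the spectral type in infinite volume. The unitary form of diagonal disorder consists in multiplying a fixed unitary matrix $S$ by independent phases. Tanner \cite{Tan} conjectured that this gives random matrix statistics when the spectral gap of the Markov matrix $|S_{ab}|^2$ is large compared with $1/N$. There are supersymmetric derivations in the physics literature on quantum graphs \cite{GA,PW}. A basic example is the kicked rotor with random phases \cite{FGP,Izr}. I am not aware of a proof of Wigner-Dyson statistics in either setting.

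\vspace{.2cm}

Theorem~\ref{theo-main} proves Wigner-Dyson statistics for symmetric $S$ under a condition on the classical Markov chain alone. It contains a quantitative version of Tanner's conjecture (Corollary~\ref{coro-tanner}). Theorem~\ref{theo-rotor} applies it to the kicked rotor of kick strength $t$ on a torus of side $L$. The range covered is $L\leq t^2/(\log t)^C$ in dimension one, where localization is predicted to set in at $L\sim t^2$ \cite{Izr}, and $L\leq \exp(t^c)$ in higher dimensions. The nearest neighbor Anderson model at fixed disorder is not covered, and neither are systems without time reversal symmetry.

\vspace{.2cm}

The proof does not use Dyson's Brownian motion. The phases are viewed as boundary conditions on $N$ channels and are imposed one at a time. The reduced scattering matrices are shown to have small entries at all stages (Section~\ref{sec-flat}), and the outgoing waves to become Gaussian (Section~\ref{sec-gauss}). This allows one to replace $k$ of the phases by a Haar distributed boundary condition, for which the statistics can be computed. Three ideas are borrowed. That averaging over one phase eliminates a vertex of an electrical network is a form of B\"uttiker's voltage probe \cite{But}, and the identity behind Proposition~\ref{prop-form} is used in \cite{O2} to prove pure point spectrum in dimension two. The matrix martingale of Section~\ref{sec-flat} is modeled on the approximate Gaussian elimination of Kyng and Sachdeva \cite{KS}. Following the moments of wave amplitudes along a random evolution is in the spirit of Bourgade and Yau \cite{BY}. Two standard facts are recalled in the appendices.

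\section{Setup and review of needed results}

\noindent {\bf Notations:} For a matrix $A$, the operator, Hilbert-Schmidt and trace norms are $\|A\|$, $\|A\|_\HS$ and $\|A\|_{\rm tr}$, and $|A|_\infty=\max|A_{ab}|$. A real symmetric matrix is identified with its quadratic form. On any finite set, $\Pi$ is the orthogonal projection onto the constants. For $B\subset\{1,\ldots,N\}$, $\pi_B:\CC^B\to\CC^N$ is the inclusion. Throughout $\ell=\log N$, and $C,c$ are positive constants independent of $N$ and $S$.

\subsection{Diagonal boundary conditions and the Markov chain}

Let $S=S^T$ be a unitary $N\times N$ matrix. Let $D={\rm diag}(d_a)$ have independent entries, uniform on the unit circle, and set $U=D^2={\rm diag}(u_a)$. The rescaled eigenphases of $US$ are the zeros of
$$
\Phi(z)\;=\;\det(\one-\omega\,US)\;,\qquad \omega=e^{\imath z/N}\;.
$$
Counted with multiplicity, they form a $2\pi N$-periodic point process $\Zz$ on $\RR$. The law of $U$ is invariant under a global phase, so $\Zz$ has intensity $dz/2\pi$.

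\vspace{.2cm}

The matrix $P=(|S_{ab}|^2)$ is symmetric and stochastic. Put $\Ll=\one-P$. If $P$ is irreducible, define
$$
\Gamma\;=\;(\Ll+\Pi)^{-1}-\one\;,\qquad \theta(S)\;=\;\max\{|P|_\infty,|\Gamma|_\infty\}\;,
$$
and otherwise set $\theta(S)=\infty$. Suppose that the second largest eigenvalue of $P$ is at most $1-g$, with $0<g\leq1$. One has $\Gamma=(P-\Pi)+(P-\Pi)(\Ll+\Pi)^{-1}(P-\Pi)$ and $\|(P-\Pi)e_a\|^2\leq|P|_\infty$. Hence
\begin{equation}
\label{eq-gap}
\theta(S)\;\leq\;2\,|P|_\infty/g\;.
\end{equation}

\subsection{Closing the channels one at a time}

Let $y_1,\ldots,y_N$ be a uniformly random ordering of the indices, independent of $D$. At stage $n=N,N-1,\ldots,0$ the channels in $\Lambda_n=\{y_1,\ldots,y_n\}$ are open and the others are closed. Let $\Ff_n$ be generated by $(y_m,u_{y_m})_{m>n}$, let $\pi_n=\pi_{\Lambda_n}$, and let $U_n$ be $U$ with the entries in $\Lambda_n$ replaced by $0$. For $|\omega|\leq1$ set
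$$
G_n(\omega)\;=\;(S^*-\omega U_n)^{-1}\;,\qquad S_n(\omega)\;=\;\pi_n^*G_n(\omega)\pi_n\;.
$$
The argument $\omega=1$ is omitted. In that case the inverse exists almost surely, because the determinant is a non-zero polynomial in the phases. All these matrices are symmetric, and $G_N=S$. The wave going out from a closed channel $x$ is
$$
\xi_x\;=\;d_x\,\pi_n^*G_ne_x\;\in\;\CC^{\Lambda_n}\;.
$$
It is $\Ff_n$-measurable up to a sign.

\begin{proposi}
\label{prop-close}
{\rm (i)} $S_n(\omega)$ is a contraction and $S_n$ is unitary. For every index $a$ one has $\|\pi_n^*G_ne_a\|^2\leq1+2|G_n(a,a)|$.

\noindent {\rm (ii)} For closed channels $x,x'$,
\begin{equation}
\label{eq-gram}
S_n\overline{\xi_x}\;=\;\xi_x\;,\qquad
\langle\xi_x,\xi_{x'}\rangle\;=\;\delta_{xx'}+2\,\Re e\bigl(d_xd_{x'}G_n(x,x')\bigr)\;.
\end{equation}
{\rm (iii)} With $y=y_n$,
\begin{equation}
\label{eq-update}
G_{n-1}\;=\;G_n+\zeta\,G_ne_ye_y^TG_n\;,\qquad \zeta\;=\;\frac{u_y}{1-u_yS_n(y,y)}\;.
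\end{equation}
Given $\Ff_n$, the index $y$ is uniform in $\Lambda_n$. If $|S_n(y,y)|\leq\frac12$, then $|\zeta|\leq2$ and, given $\Ff_n$ and $y$,
\begin{equation}
\label{eq-zeta}
\EE\,\zeta^j\;=\;0\quad(j\geq1)\;,\qquad \EE\,|\zeta|^2\;=\;(1-|S_n(y,y)|^2)^{-1}\;.
\end{equation}
\end{proposi}

\noindent {\bf Proof.} For $G=G_n(\omega)$ one has
$$
G\,(\one-|\omega|^2U_nU_n^*)\,G^*\;=\;\one+\omega GU_n+(\omega GU_n)^*\;,
$$
as one checks by multiplying by $G^{-1}$ and its adjoint. For $\omega=1$ the bracket on the left is $\pi_n\pi_n^*$. The entries of this identity give (i) and (ii). Formula \eqref{eq-update} is the resolvent identity for a rank one perturbation, and \eqref{eq-zeta} follows by expanding $\zeta$ in powers of $u_y$.
\hfill $\Box$

\vspace{.2cm}

By \eqref{eq-update}, the matrices $S_m$ with $m<n$ arise from $S_n$ by the same procedure by which they arise from $S$.

\subsection{The Dirichlet form}

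Let $P_n=(|S_n(a,b)|^2)$ and $\Ll_n=\one-P_n$, so that $\Ll_n(\phi)=\frac12\sum P_n(a,b)(\phi_a-\phi_b)^2$. These are viewed as forms on $\RR^N$. For $y\in\Lambda_n$ define
$$
\Ll_n^y(\phi)\;=\;\min_{\phi_y}\Ll_n(\phi)\;,\qquad
\Vv_n^y(\phi)\;=\;\min_{s\in\RR}\sum_{b\neq y}P_n(y,b)(\phi_b-s)^2\;.
$$
Choosing $s=\phi_y$ shows that $\sum_y\Vv_n^y\leq2\Ll_n$.

\begin{proposi}
\label{prop-form}
Let $|P_n|_\infty\leq\frac14$, $y=y_n$ and $X_n=\Ll_{n-1}-\Ll_n^y$. Then $X_n$ has mean zero given $\Ff_n$ and $y$, and $-4\Vv_n^y\leq X_n\leq4\Vv_n^y$.
\end{proposi}

\noindent {\bf Proof.} None of the three forms $\Ll_{n-1},\Ll_n^y,\Vv_n^y$ depends on $\phi_y$ or changes when a constant is added to $\phi$. So we may assume that $\phi_y=0$ and $\sum_bP_n(y,b)\phi_b=0$. Then $\Ll_n^y(\phi)=\Ll_n(\phi)$, and the vector $v_b=\phi_bS_n(b,y)$ has $\|v\|^2=\Vv_n^y(\phi)$. By \eqref{eq-update},
$$
\Ll_{n-1}(\phi)\;=\;\sum_b\phi_b^2-\sum_{b,b'}\phi_b\phi_{b'}\,|S_n(b,b')+\zeta S_n(b,y)S_n(y,b')|^2
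\;=\;\Ll_n(\phi)-2\,\Re e\bigl(\zeta\,v^T\overline{S_n}v\bigr)\;.
$$
Now use \eqref{eq-zeta} and the unitarity of $S_n$.
\hfill $\Box$

\section{Average over diagonal boundary conditions}
\label{sec-main}

Let ${\rm Sine}_1$ denote the bulk point process of the GOE with intensity $dz/2\pi$, see Appendix~B.

\begin{theo}
\label{theo-main}
Consider a sequence of symmetric unitary $N\times N$ matrices $S$ with $N\to\infty$ and
\begin{equation}
\label{eq-hyp}
\theta(S)\;\leq\;(\log N)^{-200}\;.
\end{equation}
{\rm (i)} The point process $\Zz$ converges in law to ${\rm Sine}_1$.

\noindent {\rm (ii)} Let $T>0$, let $f$ be bounded and Lipschitz, and let $\chi$ be a standard real Gaussian. Then
$$
\max_\psi\;\Bigl|\,\frac1N\sum_{x=1}^Nf\bigl(\sqrt N\,|\psi(x)|\bigr)-\EE f(|\chi|)\,\Bigr|\;\longrightarrow\;0
$$
in probability. Here $\psi$ runs over the normalized eigenvectors of $US$ belonging to points of $\Zz\cap[-T,T]$.
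\end{theo}

\noindent {\bf Remark 1} If $P$ is aperiodic, $\Gamma=\sum_{m\geq1}(P^m-\Pi)$ counts the excess visits of the classical walk. In a long wire $|\Gamma|_\infty$ is of the order of the inverse of the classical conductance. Thus \eqref{eq-hyp} is the Thouless criterion up to a power of $\log N$. No exponent in this paper has been optimized.

\vspace{.1cm}

\noindent {\bf Remark 2} If $\one-S$ is invertible, then $h=\imath(\one+S)(\one-S)^{-1}$ is real symmetric. The matrix $V=\imath(\one+U)(\one-U)^{-1}$ is a potential with independent Cauchy entries, and
$$
h+V\;=\;2\imath\,(\one-U)^{-1}(\one-US)(\one-S)^{-1}\;.
$$
This is the relation between random phases and diagonal disorder found in \cite{FGP}.

\vspace{.2cm}

Hypothesis \eqref{eq-hyp} is assumed in the rest of this section. Put $n_1=\lceil\ell^{70}\rceil$. For $n\leq n_1$, let $\mu_n$ be the law of $\pm\xi_x$ at stage $n$, where $x\notin\Lambda_{n_1}$ and the sign are chosen uniformly. Let $\gamma_n$ be the centered Gaussian measure on the real vector space $\CC^{\Lambda_n}$ with the same covariance. Finally set
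$$
\delta_n\;=\;\frac1N\,\|G_n\|_\HS+\frac1N\sum_a|G_n(a,a)|\;.
$$
The theorem rests on the following proposition, which is proved in Sections~\ref{sec-flat} and \ref{sec-gauss}.

\begin{proposi}
\label{prop-input}
There are events $\Omega_n\in\Ff_n$, depending on $N$, such that
$$
\lim_{n\to\infty}\,\limsup_{N\to\infty}\;\PP\bigl(\Omega_n^c\cup\{\delta_n>n^{-1/10}\}\bigr)\;=\;0\;,
$$
and such that, for every fixed sufficiently large $n$ and every $p\geq1$,
$$
\lim_{N\to\infty}\;\EE\;1_{\Omega_n}\Bigl\|\int\xi^{\otimes2p}\,d(\mu_n-\gamma_n)(\xi)\Bigr\|^2\;=\;0\;.
$$
\end{proposi}

If $\delta_n\leq1$, the covariance of $\mu_n$ has trace at most $4$ by \eqref{eq-gram}. Moreover $\mu_n$ is even, and Gaussian measures are determined by their moments. Hence, for fixed $n$, the bounded Lipschitz distance between $\mu_n$ and $\gamma_n$ tends to zero in probability on $\Omega_n\cap\{\delta_n\leq1\}$.

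\vspace{.2cm}

Below, $o(1)$ denotes a quantity tending to zero in probability as first $N\to\infty$ and then $n\to\infty$. For fixed $z$ with $\Im m(z)\geq0$ we use
\begin{equation}
\label{eq-A}
A=(\omega-1)G_nU_n\;,\qquad Y=G_n\pi_n\;,\qquad G_n(\omega)=(\one-A)^{-1}G_n\;.
\end{equation}
Since $|\omega-1|\leq|z|/N$, one has $\|A\|_\HS+|\Tr A|\leq|z|\,\delta_n=o(1)$.

\vspace{.2cm}

Now a small set of channels is given a non-diagonal boundary condition. Let $B=\{x_1,\ldots,x_k\}$ consist of $k$ distinct uniformly random indices, independent of $D$. For a unitary $k\times k$ matrix $W$ put
$$
\Phi_W(z)\;=\;\det\Bigl(\one-\omega\,D\bigl(\one+\pi_B(W-\one)\pi_B^*\bigr)DS\Bigr)\;.
$$
Fix real numbers $s_1,\ldots,s_r$ and define
$$
\Psi_W\;=\;\Bigl(\log\Bigl|\frac{\Phi_W(s_j+\imath)}{\Phi_W(s_j+2\imath)}\Bigr|\Bigr)_{j=1,\ldots,r}\;.
$$
Let $\Psi$ be the same vector built from $\Phi$. Let $\Psi^{(k)}$ be the one built from $\det(\one-e^{\imath z/k}W)$, with $W$ drawn from the circular orthogonal ensemble ${\rm COE}(k)$. The product formula for the sine gives
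\begin{equation}
\label{eq-linear}
\Psi_j\;=\;\frac12+\sum_{z\in\Zz}\varphi(z-s_j)\;,\qquad \varphi(s)\;=\;\frac12\,\log\frac{s^2+1}{s^2+4}\;,
\end{equation}
and likewise for $\Psi^{(k)}$. As $\varphi$ is integrable, $\Psi$ is tight. In the next two lemmas $W$ is drawn from ${\rm COE}(k)$, independently of everything else, and $f:\RR^r\to\RR$ is bounded and Lipschitz.

\begin{lemma}
\label{lem-rotate}
For every fixed $k$, $\;\EE f(\Psi_W)-\EE f(\Psi)\to0$ as $N\to\infty$.
\end{lemma}

\noindent {\bf Proof.} One has
$$
\frac{\Phi_W(z)}{\Phi(z)}\;=\;\det\bigl(\one-(W-\one)K(z)\bigr)\;,\qquad
K(z)\;=\;\omega\,\pi_B^*DG_0(\omega)D\pi_B\;.
$$
The matrix $\one+2K(z)$ is a compression of $(\one+\omega DSD)(\one-\omega DSD)^{-1}$, so its hermitian part is non-negative. Let ${\bf K}$ be the list of the $2r$ matrices $K(s_j+\imath)$, $K(s_j+2\imath)$. We claim that $(\Psi,{\bf K})$ is tight, and that each of its limit laws is invariant under ${\bf K}\mapsto O^T{\bf K}O$ for $O\in{\rm O}(k)$.

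Take the ordering of the channels independent of $B$, and let $z$ be one of the $2r$ points. With $u=\pi_n^*U\pi_n$, the resolvent identity gives
$$
F\;:=\;G_0(\omega)-G_n(\omega)\;=\;G_n(\omega)\pi_n\,M\,\pi_n^*G_n(\omega)\;,\qquad
M\;=\;(\one-\omega\,uS_n(\omega))^{-1}\omega\,u\;.
$$
For fixed $n$ the matrix $M$ is tight. Indeed, $S_n(\omega)$ is a contraction independent of $u$, and averaging over a global phase of $u$ shows that $\det(\one-\omega uS_n(\omega))$ is small only with small probability. By \eqref{eq-A}, $YMY^T=(\one-A)F(\one-A)^T$, and therefore
$$
G_0(\omega)-YMY^T\;=\;G_n+Z\;,\qquad Z\;=\;AG_n(\omega)+AF+FA^T-AFA^T\;.
$$
The eigenphases of $US$ have uniform intensity, so $\EE\|G_0(\omega)\|_\HS^2=N/(1-|\omega|^2)\leq N^2$. Together with $\|A\|_\HS=o(1)$ and $\|G_n\|_\HS=N\,o(1)$, this gives $\|Z\|_{\rm tr}=N\,o(1)$. The mean of $|Z_{xx}|$ over $x$, and the mean of $|Z_{xx'}|$ over all pairs, are both at most $\|Z\|_{\rm tr}/N$. The corresponding means for $G_n$ are at most $\delta_n$. Thus, with $\Xi=(\xi_{x_1},\ldots,\xi_{x_k})$ taken at stage $n$,
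$$
K(z)\;=\;\omega\;\Xi^TM\,\Xi+o(1)\;.
$$
Both $\Psi$ and $M$ are $\Ff_0$-measurable, while the signs of the $d_x$ are independent of $\Ff_0$. Given $\Ff_0$, the law of $\Xi$ is therefore within $Ckn_1/N$ of $\mu_n^{\otimes k}$ in total variation. By Proposition~\ref{prop-input}, $\mu_n$ can be replaced by $\gamma_n$, and $\gamma_n^{\otimes k}$ is invariant under $\Xi\mapsto\Xi O$. This proves the claim.

Now write $W=O\Theta O^T$ as in Appendix~B. Let $H(\Psi,{\bf K})$ be the average of $f(\Psi_\Theta)$ over the diagonal matrix $\Theta$. Then $\EE f(\Psi_W)=\EE\,H(\Psi,O^T{\bf K}O)$. If $\one+2K$ has non-negative hermitian part, then $\det(\one+K-e^{\imath s}\Theta K)$ is a polynomial in $e^{\imath s}$ with non-zero constant term. Hence it is non-zero almost surely, and $H$ is bounded and continuous on the closed set of such ${\bf K}$. The claim gives $\EE f(\Psi_W)-\EE f(\Psi_\Theta)\to0$. Finally, $\Psi_\Theta$ has the same law as $\Psi$, because $\Theta$ only rotates $k$ of the uniform phases.
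\hfill $\Box$

\begin{lemma}
\label{lem-haar}
$\displaystyle\lim_{k\to\infty}\limsup_{N\to\infty}\,|\EE f(\Psi_W)-\EE f(\Psi^{(k)})|=0$.
\end{lemma}

\noindent {\bf Proof.} The law of $\Psi_W$ does not involve the ordering, so we now choose the ordering such that $B=\Lambda_k$, and use \eqref{eq-A} with $n=k$. We may assume $\delta_k\leq k^{-1/10}$. Let $z$ be one of the $2r$ points. Conjugating $W$ by the phases $d_x$, $x\in B$, gives a ${\rm COE}(k)$ matrix $W'$ independent of $\Ff_k$, and
$$
\Phi_W(z)\;=\;\det(\one-U_kS)\;\det(\one-A)\;\det\bigl(\one-\omega W'S_k(\omega)\bigr)\;.
$$
The first factor does not depend on $z$ and the second is $1+o(1)$. For the third, note that $\pi_k^*A=(\omega-1)Y^TU_k$, and that $\xi_x^T=\xi_x^*S_k$ by \eqref{eq-gram}. Hence
$$
S_k(\omega)\;=\;S_k+(\omega-1)N\,QS_k+(\omega-1)Y^TU_kA(\one-A)^{-1}Y\;,\qquad
Q\;=\;\frac1N\sum_{x\notin\Lambda_k}\xi_x\xi_x^*\;.
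$$
Proposition~\ref{prop-close} gives
$$
\|Y\|_\HS^2\leq N(1+2\delta_k)\;,\qquad |\Tr Q-1|\leq2\delta_k+\frac kN\;,\qquad \|Q\|_\HS\leq2\delta_k+N^{-1/2}\;.
$$
In particular, the last term in $S_k(\omega)$ has trace norm at most $C\delta_k$. For $N$ large it follows that
$$
\omega S_k(\omega)\;=\;(e^{\imath z/k}+E)\,S_k\;,\qquad \|E\|_\HS+|\Tr E|\;\leq\;Ck^{-1/10}\;.
$$
Write $S_k=VV^T$ with $V$ unitary. Then $V^TW'V=O\Theta O^T$ is again a ${\rm COE}(k)$ matrix independent of $\Ff_k$, and the third factor equals
$$
\det(\one-e^{\imath z/k}\Theta)\;\det(\one-RE')\;,\qquad R=\Theta(\one-e^{\imath z/k}\Theta)^{-1}\;,\quad E'=O^TV^*EVO\;.
$$
By \eqref{eq-haar}, each entry of $E'$ has mean square over $O$ at most $Ck^{-2-1/5}$. The matrix $R$ is diagonal and $\EE\,\Tr|R|\leq Ck\log k$. Hence
$$
\EE\,\bigl(\,|\Tr RE'|+\|R^{1/2}E'R^{1/2}\|_\HS\bigr)\;\leq\;Ck^{-1/10}\log k\;,
$$
and $\det(\one-RE')=1+o(1)$. What remains is the function defining $\Psi^{(k)}$.
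\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-main}. (i) By the two lemmas and \eqref{eq-linear}, the linear statistics $\sum_{z\in\Zz}\phi(z)$ have asymptotically the same law as for ${\rm COE}(k)$ with $k\to\infty$, whenever $\phi$ is a finite linear combination of translates of $\varphi$. The Fourier transform of $\varphi$ is $-\pi(e^{-|s|}-e^{-2|s|})/|s|$ and has no zeros. By Wiener's theorem these combinations are dense in $L^1(\RR)$. Both point processes satisfy $\EE\sum|\phi(z)|=\|\phi\|_{L^1}/2\pi$. So the statement extends to all continuous $\phi$ of compact support, and (i) follows from Appendix~B.

(ii) By (i), the points of $\Zz\cap[-T,T]$ are simple with probability tending to one. For such a point let $(S^*-\omega U)\psi=0$ and $\|\psi\|=1$. The eigenvector of $US$ is $U\psi$, which has the same moduli. The vector $D\psi$ is an eigenvector of the symmetric unitary $DSD$, so it can be chosen real. Applying $G_n$ to the equation gives $\psi=A\psi+Yv$ with $v=\omega\pi_n^*U\psi$. Thus, for closed $x$,
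$$
\sqrt N\,d_x\psi(x)\;=\;\sqrt N\,\xi_x^Tv+\sqrt N\,d_x(A\psi)(x)\;.
$$
The last term has mean square over $x$ at most $T^2\delta_n^2=o(1)$. Invariance under a global phase gives $\EE\sum_\psi|\psi(a)|^2=T/\pi N$ for each index $a$. Therefore $\max_\psi\sqrt N\|v\|$ is tight for fixed $n$, and the mass of the $\psi$'s on $\Lambda_{n_1}$ tends to zero. So $\Re e(\sqrt N\xi^Tv)$ has variance $1+o(1)$ under $\mu_n$. By Proposition~\ref{prop-input} it is asymptotically Gaussian, uniformly for bounded $\sqrt Nv$.
\hfill $\Box$

\section{Flatness of the reduced scattering matrices}
\label{sec-flat}

The next result does not use \eqref{eq-hyp}. It will be applied both to $S$ and to the matrices $S_n$.

\begin{proposi}
\label{prop-flat}
Let $N$ exceed an absolute constant, let $\theta\geq\theta(S)$ and $1\leq n\leq N$, and suppose that $\vartheta=\theta+\frac1n\leq\ell^{-16}$. Then, with probability at least $1-N^{-5}$,
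$$
|G_n|_\infty^2\;\leq\;\ell^6\vartheta\;,\qquad \|P_n-\Pi\|\;\leq\;5n\theta+2\ell^5\vartheta^{1/2}\;.
$$
\end{proposi}

The proof compares $P_m$ with the classical chain watched on $\Lambda_m$. Let $\overline\Ll_m=\one-\overline P_m$ be the form obtained by minimizing $\Ll$ over the variables outside $\Lambda_m$. Then $\overline P_m(a,\cdot)$ is the hitting distribution on $\Lambda_m$ of the chain $P$ started from the distribution $P(a,\cdot)$.

\begin{lemma}
\label{lem-hit}
For all $a,b\in\Lambda_m$ one has $|\overline P_m(a,b)-\frac1m|\leq5\,\theta(S)$.
\end{lemma}

\noindent {\bf Proof.} Let $\nu=P(a,\cdot)$ and $\nu'=\overline P_m(a,\cdot)$. Let $g$ be the expected number of visits before hitting $\Lambda_m$. Then $\Ll g=\nu-\nu'$, so $g=(\one+\Gamma)(\nu-\nu')+s$ for a constant $s$. As $g$ vanishes on $\Lambda_m$, there one has $\nu'=s+\nu+\Gamma(\nu-\nu')$. So the values of $\nu'$ on $\Lambda_m$ lie in an interval of length $5\,\theta(S)$, and their mean is $\frac1m$.
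\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Proposition~\ref{prop-flat}. Put $\rho=\ell^2\vartheta$, $\beta=\ell^6\vartheta$ and $\epsilon=\ell^2\beta^{1/2}$. Consider the following conditions at stage $m$:

\vspace{.1cm}

\noindent (a) $\;|G_m|_\infty^2\leq\beta$;

\noindent (b) $\;\sum_{b\in\Lambda_m}|G_m(a,b)|^4\leq\rho$ for all $a\in\{1,\ldots,N\}$;

\noindent (c) $\;-\epsilon\Ll\leq\sum_{m'>m}X_{m'}\leq\epsilon\Ll$.

\vspace{.1cm}

\noindent They hold for $m=N$. Stop the process at stage $n$, or earlier at the first stage at which one of them fails. We apply \eqref{eq-freedman} to $O(N^2)$ stopped martingales, using $\sum_{m>n}\frac1m\leq\ell$. This will show that, outside an event of probability $N^{-5}$, all three conditions still hold when the process stops. It then stops at stage $n$.

First let us draw a consequence of (c). By the definition of $X_{m'}$,
$$
\Ll+\sum_{m'>m}X_{m'}\;=\;\Ll_m+\sum_{m'>m}\bigl(\Ll_{m'}-\Ll_{m'}^{y_{m'}}\bigr)\;.
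$$
The terms in the last sum are non-negative. They can all be made zero by choosing $\phi_{y_{m+1}},\phi_{y_{m+2}},\ldots$ in turn. Hence (c) implies $\Ll_m\leq2\Ll$ and, after minimizing, $(1-\epsilon)\overline\Ll_m\leq\Ll_m\leq(1+\epsilon)\overline\Ll_m$. In particular
\begin{equation}
\label{eq-compare}
\|P_m-\overline P_m\|\;\leq\;2\epsilon\;.
\end{equation}
At $m=n$, condition (a), \eqref{eq-compare} and Lemma~\ref{lem-hit} give the two assertions of the proposition.

\vspace{.1cm}

{\it Condition} (a). By \eqref{eq-update}, $G_m(a,b)$ is a martingale with increments $\zeta G_m(a,y)G_m(y,b)$. They are bounded by $2\beta$. By (b) and the Cauchy-Schwarz inequality, their conditional variance is at most $4\rho/m$. So the deviation from $S_{ab}$ is at most $C(\ell^{3/2}\rho^{1/2}+\ell^2\beta)\leq\frac12\beta^{1/2}$. Also $|S_{ab}|\leq\frac12\beta^{1/2}$.

\vspace{.1cm}

{\it Condition} (b). Fix $a$ and put $g=\pi_m^*G_me_a$ and $q_b=|g_b|^2$. Then $\sum_bq_b\leq2$ by Proposition~\ref{prop-close}(i). Closing $y$ replaces $g_b$ by $g_b+\zeta S_m(b,y)g_y$ and deletes one component. Expanding the fourth power, $\sum_b|g_b|^4$ increases by at most $M+M'$, where
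$$
M\;=\;4\,\Re e(\zeta g_y\eta_y)\;,\qquad \eta_y\;=\;\sum_bq_b\,\overline{g_b}\,S_m(b,y)\;,\qquad
M'\;=\;C\bigl(q_y(P_mq)_y+\beta q_y^2\bigr)\;.
$$
By unitarity, $\sum_y|\eta_y|^2=\sum_bq_b^3\leq\beta\rho$. So $M$ has mean zero, is bounded by $8\beta\rho^{1/2}$, and has conditional variance at most $C\beta^2\rho/m$. Next, $0\leq M'\leq C\beta^2$. By Lemma~\ref{lem-hit} and \eqref{eq-compare}, $\langle q,P_mq\rangle\leq20\vartheta+2\epsilon\rho$. So the conditional mean of $M'$ is at most $C(\vartheta+\epsilon\rho)/m$, and its conditional variance is at most $C\beta^2\rho/m$. Since $\beta\leq\rho^{1/2}$, we obtain
$$
\sum_b|g_b|^4\;\leq\;\theta+C\ell(\vartheta+\epsilon\rho)+C\ell^2\beta\rho^{1/2}\;\leq\;C\rho/\ell\;\leq\;\rho\;.
$$

{\it Condition} (c). For a form $X$ which is insensitive to constants, write $\widetilde X=\Ll^{-1/2}X\Ll^{-1/2}$, with the inverse taken on the complement of the constants. There $\Ll^{-1}=\one+\Gamma$. Let $\nu$ be the diagonal matrix with entries $P_m(y,b)$. Since $\Vv_m^y\leq\nu$ and $\Tr\,\nu=1$,
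$$
\|\widetilde\Vv_m^y\|\;\leq\;\|\nu^{1/2}(\one+\Gamma)\nu^{1/2}\|\;\leq\;\beta+\theta\;\leq\;2\beta\;.
$$
By Proposition~\ref{prop-form}, $\widetilde X_m=(\widetilde\Vv_m^y)^{1/2}Z(\widetilde\Vv_m^y)^{1/2}$ with $\|Z\|\leq4$. Thus $\|\widetilde X_m\|\leq8\beta$ and $\widetilde X_m^2\leq32\beta\,\widetilde\Vv_m^y$. As $\sum_y\Vv_m^y\leq2\Ll_m\leq4\Ll$, the conditional mean of $\widetilde X_m^2$ has norm at most $128\beta/m$. Hence $\|\sum\widetilde X_{m'}\|\leq C(\ell^{3/2}\beta^{1/2}+\ell^2\beta)\leq\epsilon$.
\hfill $\Box$

\vspace{.2cm}

The logarithms in this estimate can be reduced by restarting it. Let $\Gg_n$ be the event
$$
|P_n|_\infty\;\leq\;n^{-9/10}\;,\qquad \|P_n-\Pi\|\;\leq\;n^{-2/5}\;.
$$
For $n\leq n_1$, let $\Omega_n$ be the event that $|G_{n_1}|_\infty^2\leq n_1^{-9/10}$ and that $\Gg_m$ holds for all $n\leq m\leq n_1$.

\begin{coro}
\label{coro-flat}
Under \eqref{eq-hyp}, $\;\limsup_{N\to\infty}\PP(\Omega_n^c)\leq Cn^{-9}$ for all $n$.
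\end{coro}

\noindent {\bf Proof.} For $n_1\leq m\leq n_1^2$, apply Proposition~\ref{prop-flat} with $\theta=\ell^{-200}$. Here $\vartheta\leq2/m$, $\ell^7\leq m^{1/10}$ and $m^{7/5}\leq C\ell^{196}$. So $\Gg_m$ and $|G_m|_\infty^2\leq m^{-9/10}$ hold with probability at least $1-N^{-5}$. Now let $m<n_1$ exceed an absolute constant. On $\Gg_{m^2}$ one has $\theta(S_{m^2})\leq4m^{-9/5}$ by \eqref{eq-gap}. Proposition~\ref{prop-flat}, applied conditionally to $S_{m^2}$, shows that $\PP(\Gg_{m^2}\setminus\Gg_m)\leq m^{-10}$. Sum over $m\geq n$.
\hfill $\Box$

\section{Gaussian distribution of the outgoing waves}
\label{sec-gauss}

For $n\leq n_1$, let $\Rr_n$ be the real span of the $\xi_x$ with $x\notin\Lambda_{n_1}$. By \eqref{eq-gram}, the inner product is real on $\Rr_n$. Closing $y=y_n$ acts on these waves by the linear map
$$
(\Tt\xi)(b)\;=\;\xi(b)+\zeta\,S_n(b,y)\,\xi(y)\;,\qquad b\in\Lambda_{n-1}\;.
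$$
It carries $\mu_n$ to $\mu_{n-1}$, and hence $\gamma_n$ to $\gamma_{n-1}$. By \eqref{eq-gram} and \eqref{eq-update},
\begin{equation}
\label{eq-gramstep}
\langle\Tt\xi,\Tt\xi'\rangle\;=\;\langle\xi,\xi'\rangle+2\,\Re e\bigl(\zeta\,\xi(y)\xi'(y)\bigr)\;,\qquad \xi,\xi'\in\Rr_n\;.
\end{equation}
We show that the moments of $\mu_n-\gamma_n$ do not grow under this evolution, when measured in a suitable norm.

\vspace{.2cm}

Let $r(\xi)=\|\xi\|^2$ and $q(\xi)=(|\xi(b)|^2)_{b\in\Lambda_n}$. Fix $p\geq1$ and $\alpha\geq1$. For a signed measure $\sigma$ on $\Rr_n$ with finite moments, and for $i+j+l=p$, define
$$
T_{ijl}\;=\;\int r^i\;q^{\otimes j}\otimes\xi^{\otimes2l}\,d\sigma\;,\qquad
w_{jl}\;=\;n^{3(j+l)/4}\alpha^j\;,\qquad
\Dd_n(\sigma)\;=\;\sum_{i+j+l=p}w_{jl}\,\|T_{ijl}\|^2\;.
$$
Thus
\begin{equation}
\label{eq-kernel}
\|T_{ijl}\|^2\;=\;\iint\bigl(r(\xi)r(\xi')\bigr)^i\,\langle q(\xi),q(\xi')\rangle^j\,\langle\xi,\xi'\rangle^{2l}\,d\sigma(\xi)\,d\sigma(\xi')\;.
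\end{equation}

\begin{lemma}
\label{lem-tensor}
For each $p$ there are $\alpha$ and $C_p$ such that, for $n\geq5$, on $\Gg_n$, and for every $\Ff_n$-measurable $\sigma$,
$$
\EE\bigl(\Dd_{n-1}(\Tt_*\sigma)\,\big|\,\Ff_n\bigr)\;\leq\;(1+C_p\,n^{-9/8})\;\Dd_n(\sigma)\;.
$$
\end{lemma}

\noindent {\bf Proof.} Write $\Dd=\Dd_n(\sigma)$, and let $\Dd^+$ be its part with $j+l\geq1$. Fix $(i,j,l)$. Under $\Tt$, the inner product in \eqref{eq-kernel} changes by \eqref{eq-gramstep}, $r$ becomes $r+\dot r$, and $q$ becomes $q+\dot q+\ddot q$, where
$$
\dot r=2\,\Re e\bigl(\zeta\xi(y)^2\bigr)\;,\quad
\dot q_b=2\,\Re e\bigl(\zeta\,S_n(b,y)\,\overline{\xi(b)}\,\xi(y)\bigr)\;,\quad
\ddot q_b=|\zeta|^2P_n(b,y)\,|\xi(y)|^2\;.
$$
In addition the component $b=y$ of $q$ is deleted. We keep it, which can only increase the norm.

Multiply out \eqref{eq-kernel}, writing each real part as a sum of two conjugate terms. The number of terms depends only on $p$. Consider a term with $m$ dotted factors in the variable $\xi$ and $m'$ dotted factors in $\xi'$, in which $s$ inner products are replaced by $\zeta\xi(y)\xi'(y)$ or its conjugate. It is a bounded monomial in $\zeta,\overline\zeta$ times the pairing of two tensors $T_y$ and $T'_y$. These are the integrals over $\xi$ and over $\xi'$, and the pairing is at most $\|T_y\|\,\|T'_y\|$ in modulus. We claim that
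\begin{equation}
\label{eq-dots}
w_{jl}\sum_y\|T_y\|^2\;\leq\;C_{p,\alpha}\;n^{-3m/4}\,\Dd\qquad\mbox{if }m+s\geq1\;.
\end{equation}
Indeed, $\xi\mapsto\xi$ and $\xi\mapsto\overline\xi$ both extend to complex linear isometries from the complexification of $\Rr_n$ into $\CC^{\Lambda_n}$. So $T_y$ arises from one of the tensors $T_{i'j'l'}$ by evaluating at least one index at $y$ and applying bounded maps to the others. Evaluating indices at a common $y$ and summing over $y$ is a restriction to a diagonal, which does not increase the squared norm. It remains to record the factor contributed by each dot.
\begin{itemize}
\item A factor $\dot r$ replaces $r$ by two factors $\xi$. The weight of the resulting tensor is larger by $n^{3/4}$, which contributes $n^{-3/4}$.
\item A factor $\dot q$ replaces $q$ by two factors $\xi$, one of which is multiplied by the diagonal matrix $S_n(\cdot,y)$ or its conjugate. This contributes $\alpha\,n^{-9/10}$.
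\item A factor $\ddot q$ replaces $q$ by $q_y$ times the vector $P_n(\cdot,y)$, whose squared norm is at most $n^{-9/10}$.
\end{itemize}
This proves \eqref{eq-dots}. If $m=s=0$, then $T_y=T_{ijl}$ and the left side of \eqref{eq-dots} is at most $n\Dd$.

Now multiply each term other than the unperturbed one by $w_{jl}$, average it over $u_y$, and sum over $y$. Up to exchanging $\xi$ and $\xi'$, there are four cases.

\vspace{.1cm}

\noindent (1) $m+s\geq1$, $m'+s\geq1$ and $m+m'\geq1$. By \eqref{eq-dots} and the Cauchy-Schwarz inequality, the sum is at most $C_{p,\alpha}n^{-3/8}\Dd$.

\vspace{.1cm}

\noindent (2) $s=m'=0$ and $m\geq2$. In the same way, the sum is at most $C_{p,\alpha}n^{1/2-3/4}\Dd$.

\vspace{.1cm}

\noindent (3) $s=m'=0$ and $m=1$. The terms with $\dot r$ or $\dot q$ have mean zero. In the term with $\ddot q$ we may replace $\EE|\zeta|^2=1+O(n^{-9/10})$ by $1$, at the cost of $C_{p,\alpha}n^{1/2-3/8-9/10}\Dd$. The sum over $y$ then replaces one factor $q$ by $P_nq=(P_n-\Pi)q+\Pi q$. The first part contributes at most $n^{-2/5}\Dd$. The vector $\Pi q$ is $r$ times a fixed vector of norm $n^{-1/2}$, so the second part involves $T_{i+1,j-1,l}$. It contributes at most $(\alpha n^{3/4}/n)^{1/2}\Dd$.

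\vspace{.1cm}

\noindent (4) $m=m'=0$ and $s\geq1$. If the monomial is $\zeta^s$ or $\overline\zeta^s$, the mean vanishes by \eqref{eq-zeta}. Otherwise both tensors contain the factor $|\xi(y)|^2=q_y$. The sum is then at most $C_p\,w_{jl}\|T_{i,j+1,l-1}\|^2\leq C_p\,\alpha^{-1}\Dd^+$, with $C_p$ independent of $\alpha$.

\vspace{.1cm}

The index $y$ is uniform among $n$ values. Moreover, on passing from $n$ to $n-1$, each weight with $j+l\geq1$ is multiplied by at most $1-\frac3{4n}$. Therefore
$$
\EE\bigl(\Dd_{n-1}(\Tt_*\sigma)\,\big|\,\Ff_n\bigr)\;\leq\;\Dd+\frac1n\Bigl[\Bigl(\frac{C_p}\alpha-\frac34\Bigr)\Dd^++C_{p,\alpha}\,n^{-1/8}\,\Dd\Bigr]\;.
$$
Choose $\alpha\geq2C_p$.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Proposition~\ref{prop-input}. We use the events $\Omega_n$ of Corollary~\ref{coro-flat}. First consider stage $n_1$ on $\Omega_{n_1}$, and put $\beta=n_1^{-9/10}$. By \eqref{eq-gram},
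$$
r(\xi_x)=1+O(\beta^{1/2})\;,\qquad \langle q(\xi_x),q(\xi_{x'})\rangle\leq2\beta\;,\qquad \langle\xi_x,\xi_{x'}\rangle^2\leq4\beta\quad(x\neq x')\;.
$$
Pairs with $x=x'$ have weight $O(1/N)$. So for $\sigma=\mu_{n_1}$ one has $\|T_{ijl}\|^2\leq C_p\beta^{j+l}$ and $T_{p00}\to1$.

The same holds for $\sigma=\gamma_{n_1}$. Indeed, the means of $r$, of $\langle q(\xi),q(\xi')\rangle$ and of $\langle\xi,\xi'\rangle^2$ depend only on the covariance. The variance of $r$ is twice the last of these means. All $L^s$ norms, $1\leq s<\infty$, of Gaussian polynomials of bounded degree are equivalent, so H\"older's inequality gives the bounds.

As $n_1^{3/4}\beta\to0$, it follows that $\Dd_{n_1}(\mu_{n_1})\leq C_p$ and $\Dd_{n_1}(\mu_{n_1}-\gamma_{n_1})\to0$, uniformly on $\Omega_{n_1}$. Now $\Omega_{n-1}\subset\Omega_n\subset\Gg_n$ and $\sum n^{-9/8}<\infty$. So Lemma~\ref{lem-tensor} gives, uniformly for $5\leq n\leq n_1$,
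\begin{equation}
\label{eq-Dbound}
\EE\;1_{\Omega_n}\Dd_n(\mu_n)\;\leq\;C_p\;,\qquad
\EE\;1_{\Omega_n}\Dd_n(\mu_n-\gamma_n)\;\longrightarrow\;0\;.
\end{equation}
The term $T_{00p}$ in the second statement is the assertion about moments.

It remains to bound $\delta_n$. Apply the first statement of \eqref{eq-Dbound} to $T_{010}$, and to $T_{020}$, whose trace is at most $m^{1/2}\|T_{020}\|$ at stage $m$. This gives
\begin{equation}
\label{eq-two}
\EE\;1_{\Omega_m}\sum_y\Bigl(\int|\xi(y)|^2d\mu_m\Bigr)^2\leq Cm^{-3/4}\;,\qquad
\EE\;1_{\Omega_m}\int\sum_y|\xi(y)|^4d\mu_m\leq Cm^{-1/4}\;.
\end{equation}
By \eqref{eq-update} and \eqref{eq-zeta}, on $\Omega_m$,
\begin{equation}
\label{eq-square}
\EE\bigl(|G_{m-1}(a,b)|^2\,\big|\,\Ff_m\bigr)\;\leq\;|G_m(a,b)|^2+\frac4m\sum_{y\in\Lambda_m}|G_m(a,y)|^2\,|G_m(b,y)|^2\;.
\end{equation}
For $a=b$, Proposition~\ref{prop-close}(i) bounds the last term by $\frac Cm(1+|G_m(a,a)|^2)$. Iterating, $|G_m(a,a)|^2$ and $\|\pi_m^*G_me_a\|^4$ have expectation at most $n_1^C$ on $\Omega_m$, conditionally on $\Ff_{n_1}$. So the $n_1$ rows $a\in\Lambda_{n_1}$, which are not represented in $\mu_m$, contribute at most $n_1^C$ to the sums below, and $n_1^C/N\to0$. Sum \eqref{eq-square} over $n<m\leq n_1$, once over all pairs $a,b$ and once over $a=b$. With \eqref{eq-two} this yields
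$$
\limsup_{N\to\infty}\;\EE\;1_{\Omega_n}\frac{\|G_n\|_\HS^2}{N^2}\;\leq\;Cn^{-3/4}\;,\qquad
\limsup_{N\to\infty}\;\EE\;1_{\Omega_n}\frac1N\sum_a|G_n(a,a)|^2\;\leq\;Cn^{-1/4}\;.
$$
Hence $\limsup_N\PP(\Omega_n\cap\{\delta_n>n^{-1/10}\})\leq Cn^{-1/20}$. Corollary~\ref{coro-flat} completes the proof.
\hfill $\Box$

\section{Unistochastic ensembles and the kicked rotor}

The first application follows at once from \eqref{eq-gap}.

\begin{coro}
\label{coro-tanner}
Let $S$ be symmetric and unitary, and let the second largest eigenvalue of $P$ be at most $1-g$, with $0<g\leq1$. If $g\geq2\,(\log N)^{200}\max_{a,b}|S_{ab}|^2$, then both conclusions of Theorem~\ref{theo-main} hold.
\end{coro}

For entries of size $|S_{ab}|^2=O(1/N)$ this is Tanner's threshold $g\gg1/N$ up to a power of $\log N$. The discrete Fourier matrix and symmetric Hadamard matrices, for which $P=\Pi$, are the simplest examples.

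\vspace{.2cm}

The second application has a spatial structure. Let $\Delta$ be the adjacency matrix of the torus $(\ZZ/L\ZZ)^d$, so that $N=L^d$. The kicked rotor with random phases is the unitary $Ue^{-\imath t\Delta}$. Up to rapidly decaying tails it is a band matrix of width proportional to $t$, and its disorder is purely diagonal.

\begin{theo}
\label{theo-rotor}
Fix $d\geq1$. Let $t\to\infty$ and $L\geq8t$, with
$$
L\;\leq\;t^2(\log t)^{-201}\quad\mbox{if }d=1\;,\qquad
L\;\leq\;\exp\bigl(t^{1/401}\bigr)\quad\mbox{if }d\geq2\;.
$$
Then both conclusions of Theorem~\ref{theo-main} hold for $S=e^{-\imath t\Delta}$.
\end{theo}

\noindent {\bf Proof.} The matrix $S$ is symmetric and unitary, and $P$ is a convolution. Its eigenvalues are $\widehat P(\kappa)=\prod_{j=1}^d\lambda(\kappa_j)$, where the $\kappa_j\in(-\pi,\pi]$ are multiples of $2\pi/L$. For one such component $\kappa$, with $\kappa'$ running over the same set,
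$$
\lambda(\kappa)\;=\;\frac1L\sum_{\kappa'}e^{-2\imath t(\cos\kappa'-\cos(\kappa'-\kappa))}
\;=\;\sum_{m\in\ZZ}e^{-\imath mL\kappa/2}\,J_{mL}\bigl(4t\sin\tfrac\kappa2\bigr)\;.
$$
The Bessel functions satisfy $|J_\nu(s)|\leq(e|s|/2|\nu|)^{|\nu|}$ for integers $\nu\neq0$. As $L\geq8t$, the terms with $m\neq0$ sum to $O(e^{-cL})$. Furthermore $|J_0(s)|\leq C|s|^{-1/2}$ and $1-|J_0(s)|\geq c\min\{1,s^2\}$. Hence, for $\kappa\neq0$,
$$
\frac{|\widehat P(\kappa)|}{1-\widehat P(\kappa)}\;\leq\;C\,(t|\kappa|)^{-1/2}+C\,(t|\kappa|)^{-2}\;.
$$
The matrix $\Gamma$ has the eigenvalues $\widehat P/(1-\widehat P)$ for $\kappa\neq0$, and the eigenvalue $0$ for $\kappa=0$. Fourier inversion therefore gives
$$
\theta(S)\;\leq\;\frac1N+\frac2N\sum_{\kappa\neq0}\frac{|\widehat P(\kappa)|}{1-\widehat P(\kappa)}
\;\leq\;\frac C{t^{1/2}}+\frac C{t^2}\cdot
\left\{\begin{array}{ll}L\;,&d=1\;,\\ \log L\;,&d\geq2\;.\end{array}\right.
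$$
In the stated ranges this implies \eqref{eq-hyp} for large $t$.
\hfill $\Box$

\section*{Appendix A: Freedman's inequality for matrices}

The following is \cite[Theorem~1.2]{Tro}, applied to a martingale and to its negative.

\begin{theo}
Let $(X_m)$ be martingale differences with values in the self-adjoint matrices of size at most $N$. Suppose that, almost surely, $\|X_m\|\leq\varrho$ and the sum of the conditional means of the $X_m^2$ has norm at most $\varsigma^2$. Then, for $s>0$, the probability that some partial sum has norm at least $s$ is at most $2N\exp\bigl(-\frac{s^2/2}{\varsigma^2+\varrho s/3}\bigr)$.
\end{theo}

With $\ell=\log N$ it is used in the form
\begin{equation}
\label{eq-freedman}
\PP\Bigl(\,\sup_m\Bigl\|\sum_{m'\leq m}X_{m'}\Bigr\|\geq\ell\varsigma+\ell^2\varrho\Bigr)\;\leq\;2N\,e^{-3\ell^2/8}\;.
\end{equation}
Complex scalar martingales are split into real and imaginary parts.

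\section*{Appendix B: reminder on the circular orthogonal ensemble}

These facts are standard, see for example \cite{For}. The ensemble ${\rm COE}(k)$ is the unique probability measure on symmetric unitary $k\times k$ matrices which is invariant under $W\mapsto V^TWV$ for all $V\in{\rm U}(k)$. It is the law of $O\Theta O^T$, where $O$ is Haar distributed in ${\rm O}(k)$ and $\Theta$ is an independent diagonal unitary. The law of $\Theta$ is invariant under a global phase, so each of its entries is uniform on the circle. As $k\to\infty$, the zeros of $\det(\one-e^{\imath z/k}W)$ converge in law to the simple point process ${\rm Sine}_1$, which is also the bulk limit of the GOE. Finally, the fourth moments of a Haar orthogonal matrix give, for every complex matrix $E$ and all $i,j$,
\begin{equation}
\label{eq-haar}
\EE\,|(O^TEO)_{ij}|^2\;\leq\;C\,k^{-2}\bigl(\|E\|_\HS^2+|\Tr E|^2\bigr)\;.
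\end{equation}

\end{document}
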